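\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\rr{\mathbb R}\def\cc{\mathbb C}\def\one{\mathbf 1}
\def\ch{\mathfrak h}\def\cH{\mathcal H}\def\cD{\mathcal D}
\def\cC{\mathcal C}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\cX{\mathcal X}\def\cG{\mathcal G}\def\cN{\mathcal N}
\def\cS{\mathcal S}\def\fM{\mathfrak M}\def\fL{\mathfrak L}
\def\fR{\mathfrak R}\def\fS{\mathfrak S}\def\G{\Gamma}
\def\dG{{\rm d}\Gamma}\def\x{\langle x\rangle}\def\p{\partial}
\def\Wick{{\rm Wick}}\def\supp{{\rm supp}\,}
\def\Re{{\rm Re}}\def\Im{{\rm Im}}

\begin{document}
\title{Asymptotic completeness for massless\\ $P(\varphi)_2$ models with variable metric}
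\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Hamiltonians
\[
H=\dG(\omega)+\int_\rr g(x):\!P(x,\varphi(x))\!:dx,\qquad
\omega=(Da(x)D+c(x))^{1/2},
\]
in the massless case, where $c(x)\to0$ at infinity. There is no infrared or ultraviolet cutoff, and the coupling is arbitrary. We first prove the conjecture of G\'erard and Panati that $H$ is bounded below.

Our main result is asymptotic completeness when $g$ decays exponentially and $c$ behaves like $\ell(\ell+1)x^{-2}$ for an integer $\ell\ge0$. All the energy above $\inf\sigma(H)$ is carried by the asymptotic bosons, and every state relaxes to a vacuum. The commutant of the asymptotic fields is finite dimensional and only records which vacuum is reached.

If $\ell\ge1$, then $H$ has a unique ground state and unitary Fock space wave operators. The case $\ell=0$ is infrared critical and contains the $P(\varphi)_2$ model, without space cutoff, between two Killing horizons. There we obtain unitary wave operators onto a coherent representation for almost every static background field.
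\end{abstract}

\section{Introduction}
\subsection{Massless $P(\varphi)_2$ models with variable metric}
The Hamiltonian $H$ quantizes the equation
\[
\p_t^2\varphi+(Da(x)D+c(x))\varphi+g(x)\p_\lambda P(x,\varphi)=0,\qquad D=-i\p_x.
\]
For $a=1$ and constant $c>0$, its asymptotic completeness is a theorem of Derezi\'nski and G\'erard \cite{DG}. G\'erard and Panati \cite{GP,GP2} extended it to variable coefficients with a positive mass at infinity. For zero mass at infinity they proved essential selfadjointness, and they conjectured that $H$ is bounded below \cite[Thm.~3.2, Remark~3.4]{GP}.

Without a mass, the energy does not control the number of bosons. A state of finite energy might then emit infinitely many soft bosons, and the methods of \cite{DG,GP} break down. This is the central difficulty in the scattering theory of massless fields.

It has mostly been studied for a small system coupled linearly to a free field. Completeness is known for a harmonically bound particle \cite{Ar1} and small perturbations of it \cite{Sp2}. It is also known for weakly coupled spin-boson models under an infrared regularity condition and the Fermi golden rule \cite{FS,DGK}; these proofs rest on the photon bound of \cite{DK}. Partial results at arbitrary coupling are in \cite{Ge,DG2}. Among other massless models, ground states for a quartic interaction with cutoffs are studied in \cite{Wa}, and completeness for chiral conformal theories and their deformations in \cite{DT}. We know of no earlier completeness theorem for a massless field with a local polynomial self-interaction.

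We prove the conjecture of \cite{GP} and develop the spectral and scattering theory of $H$ at all energies. We assume no smallness, no golden rule condition and no bound on the number of bosons.

\subsection{Content of the paper}
Sect.~\ref{prep} collects standard tools. In Sect.~\ref{model} we prove that $H$ is bounded below, by Hardy's inequality and the conditioning method of Guerra, Rosen and Simon \cite{GRS}. The main results are stated in Sect.~\ref{results}.

Sects.~\ref{kernel} and \ref{higher} contain estimates on the interaction kernel and a massless version of Rosen's higher order estimates \cite{Ro}.

In Sect.~\ref{unique} we show that the incoming and outgoing fields together determine the field inside the interaction region. This plays the role of Borchers' timelike tube theorem \cite{Bo}. The proof makes use of the nonlinearity, an idea familiar from inverse problems \cite{KLU}. In Sect.~\ref{energy} we deduce that no energy remains trapped. No Mourre estimate is needed.

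Sect.~\ref{commutant} treats the soft bosons. We work in a Lax--Phillips translation representation and compare states on the von Neumann algebras of half-lines. A quantitative form of the Reeh--Schlieder argument shows that orbits are relatively weakly compact on these algebras, and this compactness replaces the bound on the number of bosons. Uhlmann's theorem transfers the resulting convergence to the commutant of the asymptotic fields. The use of causal localization in massless scattering goes back to Buchholz \cite{Bu}. A link between completeness and absorbing states appears, for quantum Markov chains, in \cite{KM,GKL}.

The wave operators are constructed in Sect.~\ref{wave}. Appendix~\ref{app} contains the facts we need on generalized eigenfunctions.

\section{Preparations}\label{prep}
Scalar products are antilinear in the first argument. The constants $C,M$ may change from line to line.

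\subsection{Fock spaces}
On the bosonic Fock space $\G(\ch)$, with vacuum $\Omega$ and number operator $N$, we set
\[
\Phi(f)=a^*(f)+a(f),\qquad W(f)=e^{i\Phi(f)}.
\]
Thus $[\Phi(f),\Phi(f')]=2i\,\Im(f|f')$. A regular CCR representation is a multiple of the Fock representation if its number form is finite on a dense set \cite[Thm.~5.2.14]{BR}. The number form is $\sup\sum_j\|a(e_j)\xi\|^2$, the supremum being over finite orthonormal families.

\subsection{Transition probabilities}
Let $\fR$ be a von Neumann algebra. We write $\|\rho\|_\fR$ for the norm of the restriction of a functional $\rho$ to $\fR$. Let $\rho_1,\rho_2$ be the states given by unit vectors $\xi_1,\xi_2$, and set
\[
\mathsf F=\sup\{|(\xi_1|A\xi_2)|:\ A\in\fR',\ \|A\|\le1\}.
\]
By the theorems of Bures, Uhlmann and Alberti \cite{Bur,Uh,Al},
\begin{equation}\label{uhl}
2(1-\mathsf F)\le\|\rho_1-\rho_2\|_\fR\le2(1-\mathsf F^2)^{1/2}.
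\end{equation}

\subsection{Functions with a spectral gap}
The following fact is classical.
\begin{lemma}\label{gap}
Let $d_1,d_2$ be bounded continuous functions on $\rr$ whose Fourier transforms are supported in $[\epsilon,\infty[$ and $]-\infty,0]$ respectively, with $\epsilon>0$. If $d_1-d_2$ decays exponentially at $+\infty$ or at $-\infty$, then $d_1=0$.
\end{lemma}
\begin{proof}
The function $\int e^{-izt}(d_1-d_2)(t)dt$ is holomorphic in a strip adjacent to $\rr$. Its distributional boundary value vanishes on $]0,\epsilon[$, so it is zero. Hence $d_1=d_2$, and the two spectra are disjoint.
\end{proof}

\section{The massless $P(\varphi)_2$ model}\label{model}
\subsection{Definition of the model}
Let $a,c$ be bounded measurable functions with $\inf a>0$, $c\ge0$ and $c$ not a.e.\ zero. Set $h=DaD+c$ and $\omega=h^{1/2}$ on $\ch=L^2(\rr)$. Then
\begin{equation}\label{hardy}
h\ge C^{-1}(D^2+\x^{-2}).
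\end{equation}
Indeed $|f(0)|^2\le C(f|hf)$, and Hardy's inequality applies to $f-f(0)$.

On $\cH=\G(\ch)$ let $H_0=\dG(\omega)$ and $\varphi(q)=\Phi((2\omega)^{-1/2}q)$ for real $q$. (The field in \cite{GP} is $\sqrt2\varphi$, which amounts to rescaling $P$.) The interaction is
\[
V=\int g(x):\!P(x,\varphi(x))\!:dx,\qquad P(x,\lambda)=\sum_{p=0}^{2n}a_p(x)\lambda^p,
\]
where $g\ge0$, the $a_p$ are real and $a_{2n}$ is a positive constant.

For a compact interval $I\subset\,]0,\infty[$ let $\ch_I=\one_I(\omega)\ch$, and let $\ch_0=\bigcup_I\ch_I$. We denote by $\cC$ the algebraic Fock space over $\ch_0$.

\subsection{Existence and basic properties}
\begin{theorem}\label{basic}
Assume that
\[
\x^{2n}g\in L^1,\qquad \x^pga_p\in L^2\ \ (p\le2n),\qquad g|a_p|^{2n/(2n-p)}\in L^1\ \ (p<2n).
\]
Then $H=H_0+V$ is essentially selfadjoint on $\cC$ and bounded below. The lower bound depends only on $h,n,a_{2n}$ and on upper bounds for these norms. If $E:=\inf\sigma(H)$ is an eigenvalue, it is simple.
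\end{theorem}
For compactly supported $g$ these are the conditions of \cite[Thm.~3.2]{GP}, so the theorem proves the conjecture made there.

\begin{proof}
By \eqref{hardy} there is $\beta>0$ such that $\x^{-1}(D^2+1+s^2)\x^{-1}\le\beta^2(h+s^2)$ for all real $s$. Equivalently,
\[
\x^{-1}(D_t^2+h)^{-1}\x^{-1}\le\beta^2(D_t^2+D_x^2+1)^{-1}.
\]
Let $\varphi(t,x)$ be the Gaussian field with covariance $(D_t^2+h)^{-1}$. By the last inequality we can add an independent Gaussian field to $\x^{-1}\varphi$ and obtain $\beta\varphi_1$, where $\varphi_1$ is the Euclidean free field of mass one. Conditional expectation maps Wick powers to Wick powers. Hence the interaction at Euclidean time $t$ exists and equals
\[
V(t)=\mathbb E[V_1(t)\,|\,\varphi],\qquad V_1(t)=\int g(x):\!P(x,\beta\x\varphi_1(t,x))\!:dx.
\]

The massive interaction $V_1$ satisfies the hypotheses of \cite[Thm.~3.1]{GP}, with coupling function $\x^{2n}g$. By the proofs of that theorem and of \cite[Prop.~7.2]{GP}, $V_1$ and $e^{-V_1}$ lie in every $L^p$, $p<\infty$. Moreover the massive Hamiltonian is bounded below by a constant $-C$ with the stated uniformity. By Jensen's inequality $V$ and $e^{-V}$ lie in every $L^p$, and
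\begin{equation}\label{jensen}
\mathbb E\,e^{-\int_0^TV(t)dt}\le\mathbb E\,e^{-\int_0^TV_1(t)dt}\le e^{CT}.
\end{equation}

The Klein--Landau theorem \cite[Thm.~2.9]{GP} now shows that $H_0+V$ is essentially selfadjoint on $D(H_0)\cap L^4$. For $\xi$ in this space, $r^N\xi\to\xi$ in $D(H_0)$ and in $L^4$ as $r\uparrow1$. So $D(H_0)\cap D(N^n)$ is a core. Since $V$ is $N^n$-bounded, $\cC$ is a core.

Let $V_j=\max(V,-j)$. For bounded $\xi$, the Feynman--Kac formula and \eqref{jensen} give
\[
(\xi|e^{-T(H_0+V_j)}\xi)\le\|\xi\|_\infty^2e^{CT}\quad\text{for all }T>0.
\]
Hence $H_0+V_j\ge-C$. Since $H_0+V_j\to H$ on $\cC$, we get $H\ge-C$, and the Feynman--Kac formula holds for $H$. Its weight is strictly positive and $e^{-tH_0}$ is ergodic, so $e^{-tH}$ is ergodic. The last statement follows from \cite[Thm.~XIII.43]{RS}.
\end{proof}

\section{Spectral and scattering theory of massless Hamiltonians}\label{results}
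From now on we also make the following assumptions.
\begin{itemize}
\item[(S1)] The functions $a,c$ are smooth. For some integer $\ell\ge0$, $a-1$ and $c-\ell(\ell+1)x^{-2}$ are rapidly decreasing at infinity with all their derivatives.
\item[(S2)] $n\ge2$, the $a_p$ are polynomially bounded, $g\in C^1$, $g\not\equiv0$, and $|g|+|g'|\le Ce^{-\kappa|x|}$ for some $\kappa>0$.
\end{itemize}
Set $\tau_t(X)=e^{itH}Xe^{-itH}$ and $f_t=e^{-it\omega}f$. With $\delta=1/(8n)$, let
\[
\eta(k)=k\langle k\rangle^{-1-2\delta},\qquad \ch_*=D(\eta(\omega)^{-1/2}),\qquad \|f\|_*=\|\eta(\omega)^{-1/2}f\|.
\]

\begin{proposition}[Asymptotic fields]\label{asym}
The strong limits $W^\pm(f)=\lim_{t\to\pm\infty}\tau_t(W(f_t))$ exist for $f\in\ch_*$. They form regular CCR representations, and $\tau_t(W^\pm(f))=W^\pm(e^{it\omega}f)$. Their restrictions to each $\ch_I$ are multiples of the Fock representation. As $I\uparrow\,]0,\infty[$, the corresponding operators $\dG^\pm(\omega\one_I(\omega))$ increase to selfadjoint operators $H^\pm\le H-E$.
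\end{proposition}

Thus $H^\pm$ is the total energy of the asymptotic bosons. We denote by $\fM^\pm$ the von Neumann algebra generated by the $W^\pm(f)$.

\begin{theorem}[Spectrum]\label{thmspec}
One has $H=E+H^+=E+H^-$. In particular $\sigma(H)=[E,\infty[$, and the spectrum in $]E,\infty[$ is purely absolutely continuous.
\end{theorem}

A \emph{vacuum} is a state $\varpi$ of the Weyl algebra over $\ch_*$ such that $\varpi(W(f))=\lim_j\rho_j(W(f))$ for all $f$, where the $\rho_j$ are normal states on $B(\cH)$ with $\rho_j(H)\to E$. A vacuum need not be normal.

\begin{theorem}[Asymptotic completeness]\label{thmac}\leavevmode

i) The weak limits $W_\infty^\pm(f)=\lim_{t\to\pm\infty}\tau_t(W(f))$ exist for $f\in\ch_*$. For every normal state $\rho$, the numbers $\rho(W_\infty^\pm(f))$ define a vacuum.

ii) The commutant $(\fM^\pm)'$ is finite dimensional and is spanned by the $W_\infty^\pm(f)$.
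\end{theorem}

So $W^\pm$ is a finite sum of irreducible representations, and it is irreducible if the vacuum is unique. The emitted radiation and the final vacuum together generate all observables.

To identify the representation, let $\cN$ be the two dimensional space of real solutions of the differential equation $hu=0$. If $\ell=0$ these solutions grow at most linearly. In that case let $H_u$ be the Hamiltonian with polynomial $P(x,\lambda+u(x))$, and let $E(u)=\inf\sigma(H_u)$. This Hamiltonian satisfies (S2), and it quantizes the same field equation around the static background $u$.

We call $H$ \emph{regular} if $\ell\ge1$, or if $\ell=0$ and there is a linear form $m$ on $\cN$ such that
\begin{equation}\label{reg}
E(u)\ge E+m(u)-C|u|^2\quad\text{for small }u\in\cN.
\end{equation}
Condition \eqref{reg} says that the static susceptibility is finite.

\begin{theorem}[Wave operators]\label{thmwave}\leavevmode

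i) Assume that $\ell\ge1$, or that $\ell=0$ and \eqref{reg} holds with $m=0$. Then $H$ has a ground state, which is the only vacuum. There are unitary operators $\Omega^\pm:\G(\ch)\to\cH$ such that
\[
W^\pm(f)=\Omega^\pm W(f)\Omega^{\pm*},\qquad H=\Omega^\pm(E+\dG(\omega))\Omega^{\pm*}.
\]

ii) Assume that $\ell=0$ and \eqref{reg} holds with $m\ne0$. Define $u_0\in\cN$ by $\int gu_0u\,dx=-m(u)$ for $u\in\cN$, and set $z=2^{-1/2}\omega^{-3/2}(gu_0)$. Then $\omega^{1/2}z\in\ch$, $z\notin\ch$, and $H$ has no eigenvalue. There are unitary operators $\Omega^\pm$ such that
\[
W^\pm(f)=e^{-2i\Re(f|z)}\,\Omega^\pm W(f)\Omega^{\pm*},\qquad
H=\Omega^\pm\big(E+\dG(\omega)-\Phi(\omega z)+(z|\omega z)\big)\Omega^{\pm*}.
\]

iii) If $\ell=0$, then $H_u$ is regular for Lebesgue almost every $u\in\cN$.
\end{theorem}

In all regular cases the scattering operator $\Omega^{+*}\Omega^-$ is therefore unitary.

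\begin{remark}
A static two dimensional spacetime bounded by two non-degenerate Killing horizons has the metric $g(x)(dt^2-dx^2)$, with $g$ exponentially decreasing. An example is the radial part of the de Sitter--Schwarzschild exterior. The $P(\varphi)_2$ model of mass $m_0>0$ on this spacetime corresponds to $a=1$ and $c=m_0^2g$. It satisfies (S1) and (S2) with $\ell=0$, and it has no cutoff of any kind.
\end{remark}

\begin{remark}
For $\ell=0$ we do not decide whether a prescribed background, such as $u=0$, is regular. Exceptions are to be expected, because the infrared behavior is that of the Ohmic spin-boson model, which has two ground states at strong coupling \cite{Sp1}. Thms.~\ref{thmspec} and \ref{thmac} hold without exception.
\end{remark}

Complex conjugation commutes with $H$ and exchanges the two time directions. We therefore often treat only $t\to+\infty$.

\section{Properties of the interaction kernel}\label{kernel}
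\subsection{The translation representation}
The Liouville transformation of \cite[Lemma~A.3]{GP} reduces the problem to $a=1$. It preserves \eqref{hardy} and (S2). The new function $c$ equals $\ell(\ell+1)(x-x_\pm)^{-2}+O(|x|^{-\infty})$ near $\pm\infty$, for some constants $x_\pm$. It may change sign, but its positivity is used only through \eqref{hardy}. We assume $a=1$ from now on.

The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{eig}
There is a pair $\psi=(\psi_+,\psi_-)$ of solutions of $h\psi=k^2\psi$, $k\in\rr$, with $\psi(x,-k)=\overline{\psi(x,k)}$ and the following properties.

i) The map $f\mapsto(2\pi)^{-1/2}\int\overline{\psi(x,k)}f(x)dx$ is unitary from $\ch$ to $L^2(\rr_+;\cc^2)$ and turns $\omega$ into multiplication by $k$.

ii) The function $e(x,k)=\psi(x,k)/(ik)$ is smooth. For every $j$ there are $C,M$ such that
\[
|\p_k^je|\le C\x^M\quad(|k|\le2),\qquad |\p_k^j(\psi_\pm-e^{\pm ikx})|\le C\x^M|k|^{-1}\quad(|k|\ge1).
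\]

iii) The two components of $e(\cdot,0)$ form a basis of $\cN$ if $\ell=0$, and vanish if $\ell\ge1$.
\end{lemma}

We identify $\ch$ with $L^2(\rr_+;\cc^2)$ and suppress the index $\pm$. Let $\cY=H^{1/2+\delta}(\rr;\rr^2)$. For $F\in\cY$ set
\[
\hat F(k)=\int e^{iky}F(y)dy,\qquad \iota F(k)=-i(k/4\pi)^{1/2}\hat F(k)\quad(k>0).
\]
Then $\iota:\cY\to\ch_*$ is a real linear isomorphism and $(\iota F)_t=\iota F(\cdot+t)$. Moreover $\Im(\iota F_1|\iota F_2)$ is a constant multiple of $\int F_1\cdot F_2'\,dy$, so it vanishes if the supports are disjoint.

Formally $\varphi(x)=\Phi(v_x)$, where
\begin{equation}\label{vx}
v_x=\iota F_x,\qquad \hat F_x(k)=e(x,-k),\qquad |v_x(k)|\le C\x^M\min(k^{1/2},k^{-1/2}).
\end{equation}
Set $\Box=\p_t^2+h$. For $f\in\ch_*$, the function
\begin{equation}\label{wf}
w_f(t,x)=2\,\Im(v_x|f_t)
\end{equation}
solves $\Box w_f=0$ and is $O(\x^M)$ uniformly in $t$. The following lemma is also proved in Appendix~\ref{app}.

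\begin{lemma}\label{loc}
There is a dense real subspace $\cS_0\subset\ch_*$, invariant under $e^{it\omega}$, with the following property. For each $f\in\cS_0$ one has $\omega^jf\in\ch_*$ for all $j$, and there is $R$ such that $w_f(t,x)=0$ for $|t|\ge|x|+R$.
\end{lemma}

\subsection{Wick polynomials}
For $K=(k_1,\dots,k_j)$ write $|K|=j$, $a(K)=\prod a(k_i)$ and $\eta(K)=\prod\eta(k_i)$. Set
\[
\|\xi\|_{(p)}^2=\sum_{j\le p}\int_{|K|=j}\eta(K)\|a(K)\xi\|^2dK.
\]
This is a weighted $L^2$ norm in each particle sector. So $\cC$ is dense in its domain, also when the graph norm of $H_0$ or of $H_0^{1/2}$ is added.

For a symmetric tensor $\mathsf w$ in the Hilbert tensor product $\otimes^p\cY$, define $\Wick(\mathsf w)$ by linear extension of $F^{\otimes p}\mapsto\ :\!\Phi(\iota F)^p\!:$.

\begin{lemma}\label{wick}
One has $\|\Wick(\mathsf w)\xi\|\le C_p\|\mathsf w\|\,\|\xi\|_{(p)}$.
\end{lemma}
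\begin{proof}
The vector $\Wick(\mathsf w)\xi$ is a finite sum of terms $\int a^*(K)\Xi(K)dK$, where
\[
\Xi(K)=\int b(K,K')a(K')\xi\,dK',\qquad \int|b|^2\eta(K)^{-1}\eta(K')^{-1}\le C\|\mathsf w\|^2.
\]
After normal ordering, the squared norm of such a term is a finite sum of integrals
\[
\int\big(a(K_2)\Xi(K_0,K_1)\,\big|\,a(K_1)\Xi(K_0,K_2)\big).
\]
By Cauchy--Schwarz each is bounded by $\int\eta(K_2)\eta(K_1)^{-1}\|a(K_2)\Xi(K_0,K_1)\|^2$. Now apply Cauchy--Schwarz in $K'$ and use $\eta\le1$.
\end{proof}

\subsection{Decay of the kernel}
For a polynomial $Q(x,\lambda)=\sum_{p\le2n}q_p(x)\lambda^p$ we set
\[
V[Q]=\int:\!Q(x,\varphi(x))\!:dx=\sum_p\Wick(\mathsf w_p(q_p)),\qquad \mathsf w_p(q)=\int q(x)F_x^{\otimes p}dx.
\]
We also set $J(w)=V[wg\,\p_\lambda P]$ for polynomially bounded $w$.

\begin{lemma}\label{ker}
Let $1\le i\le p\le2n$.

i) $\|\mathsf w_p(q)\|+\|\langle y_i\rangle^2\mathsf w_p(q)\|\le C\|\x^Mq\|_2$.

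ii) If $q_\nu\to0$ weak-$*$ in $L^\infty$, with supports in a fixed compact set, then $\|\mathsf w_p(q_\nu)\|\to0$.

iii) $\|\mathsf w_1(q)\|\le C(\|\x^{1/2}q\|_1+\|q\|_2)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{eig}, each component of $\hat F_x$ has the form $s(k)e^{\mp ikx}+\hat r_x(k)$. Here $s$ is smooth and equals $i/k$ for large $|k|$, and $\|\langle y\rangle^2r_x\|_{H^{1/2+\delta}}\le C\x^M$.

Expand $F_x^{\otimes p}$ accordingly. A term with $j\ge1$ factors of the first kind has squared norm at most
\[
C\int b^{*j}(k)\|\hat R(k)\|^2dk,\qquad b(k)=\langle k\rangle^{-1+2\delta},\quad R(x)=q(x)r_x^{\otimes(p-j)}.
\]
Since $2\delta j<1$, we have $b\in L^{j/(j-1)}$. So the convolution power $b^{*j}$ is bounded and tends to $0$ at infinity. The term with $j=0$ is bounded by $\|R\|_{L^1}$. Applying $1-\p_{k_i}^2$ gives terms of the same form with additional powers of $x$. This proves i).

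In ii), the $R_\nu$ are bounded in $L^1\cap L^2$, and $\|\hat R_\nu(k)\|\to0$ for each $k$. Use dominated convergence for bounded $k$ and the decay of $b^{*j}$ for large $k$.

Finally $\|\mathsf w_1(q)\|^2\le C((q|h^{-1}q)+\|q\|_2^2)$, and \eqref{hardy} gives $|f(x)|\le C\x^{1/2}\|h^{1/2}f\|$. This proves iii) by duality.
\end{proof}

\section{Higher order estimates}\label{higher}
\subsection{The estimates}
Set $B=H-E+1$ and $\cD=\bigcap_jD(B^j)$. Apply Thm.~\ref{basic} to $2P$ and to $P\pm Q$. We obtain
\begin{equation}\label{form}
H_0\le CB,\qquad \pm V[gQ]\le C_MB,
\end{equation}
for every real $Q$ of degree less than $2n$ with coefficients bounded by $\x^M$.

\begin{theorem}\label{hoe}
For every $p$ and $\xi\in\cD$ one has $\|\xi\|_{(p)}\le C_p\|B^p\xi\|$.
\end{theorem}
\begin{proof}
Let $I_p(\xi)^2=\int_{|K|=p}\eta(K)\|B^{1/2}a(K)\xi\|^2dK$. Since $\dG(\eta(\omega))\le H_0\le CB$,
\begin{equation}\label{ind}
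\int_{|K|=p}\eta(K)\|a(K)\xi\|^2dK\le CI_{p-1}(\xi)^2.
\end{equation}
It suffices to prove $I_p(\xi)\le C\|B^{p+1/2}\xi\|$. This is trivial for $p=0$; assume it below $p$. By \eqref{ind}, $a(K)\xi$ and $a(K)B\xi$ lie in $\cH$ for almost every $K$ of length $p$.

For a nonempty $S\subset\{1,\dots,p\}$ let $V^S=V[g\,\p_\lambda^{|S|}P\prod_{i\in S}v_\cdot(k_i)]$. Commuting $H$ through $p$ creation operators on $\cC$ gives
\begin{equation}\label{pull}
\Big(B+\sum_ik_i\Big)a(K)\xi=a(K)B\xi-\sum_{S\ne\emptyset}V^Sa(K_{S^c})\xi
\end{equation}
for almost every $K$, weakly against a countable core of $H$ contained in $\cC$. By \eqref{vx} and \eqref{form},
\[
\|B^{-1/2}V^SB^{-1/2}\|\le C\prod_{i\in S}\langle k_i\rangle^{-1/2}.
\]
Hence the right side of \eqref{pull} lies in the dual of $D(B^{1/2})$. Therefore $a(K)\xi\in D(B^{1/2})$ and
\[
\|B^{1/2}a(K)\xi\|\le\|a(K)B\xi\|+C\sum_{S\ne\emptyset}\prod_{i\in S}\langle k_i\rangle^{-1/2}\|B^{1/2}a(K_{S^c})\xi\|.
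\]
Square and integrate, using $\int\eta(k)\langle k\rangle^{-1}dk<\infty$ and \eqref{ind} for $B\xi$.
\end{proof}

Write $\|X\|_B=\|XB^{-2n}\|$. For $p\le2n$ we have shown that
\begin{equation}\label{opb}
\|\Wick(\mathsf w)\|_B\le C\|\mathsf w\|,\qquad\text{and in particular}\quad\|\Phi(f)\|_B\le C\|f\|_*.
\end{equation}
It follows that $\cD\subset D(H_0)\cap D(V)$ and $H=H_0+V$ on $\cD$. This justifies the time derivatives computed below, which are taken between vectors of $\cD$.

\subsection{Proof of Prop.~\ref{asym}}
The derivative of $\tau_t(W(f_t))$ is
\[
i\tau_t\big(W(f_t)\,V[gP(\cdot,\lambda-w_f(t))-gP]\big).
\]
For $f\in\cS_0$ it decays exponentially in $\|\cdot\|_B$, by Lemmas~\ref{loc} and \ref{ker}. We also have
\begin{equation}\label{equi}
\|W(f)-W(f')\|_B\le C(1+\|f\|)\|f-f'\|_*.
\end{equation}
So the limits exist in $\|\cdot\|_B$ for all $f\in\ch_*$. The Weyl relations, regularity and covariance follow.

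Since $\|\Phi(f)^2\|_B\le C\|f\|_*^2$, the generators satisfy $\Phi^\pm(f)=\lim\tau_t(\Phi(f_t))$ in $\|\cdot\|_B$. Differentiating in $t$ gives, for every $s$,
\begin{align}
a^\pm(f)&=\tau_s(a(f_s))-i\int_s^{\pm\infty}\tau_t\big(J((f_t|v_\cdot))\big)dt,\label{yfa}\\
\Phi^\pm(f)&=\tau_s(\Phi(f_s))-\int_s^{\pm\infty}\tau_t\big(J(w_f(t))\big)dt.\label{yf}
\end{align}
By covariance, $\Phi^\pm(f)$ maps $\cD$ continuously into itself if $f\in\cS_0\cup\ch_0$.

The number form of $W^\pm$ over $\ch_I$ is bounded by $C_IB$, because $\dG(\one_I(\omega))\le C_IH_0$. Thus
\begin{equation}\label{fact}
\cH\simeq\G(\ch_I)\otimes\mathcal K_I^\pm,
\end{equation}
with $W^\pm(\ch_I)$ acting on the first factor. By covariance, $H_I^\pm:=H-\dG^\pm(\omega\one_I(\omega))$ acts on the second factor. It is bounded below by $E$, because $\dG(\omega\one_I(\omega))\Omega=0$. For each sign, the $H_I^\pm$ commute with each other and with $H$, and they decrease with $I$. Their limit is $H-H^\pm$. \qed

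\section{Unique continuation from infinity}\label{unique}
Consider the hermitian forms $X$ on $\cD$ such that $\|B^{-j}XB^{-j}\|<\infty$ for some $j$. A sequence of such forms is said to converge if it converges in one of these norms.

\begin{proposition}\label{uc}
Let $\cZ$ be a real vector space of such forms, closed under convergence. Assume that $\cZ$ contains $\one$ and all $\Phi^\pm(f)$, $f\in\ch_*$. Assume also that $\cZ$ is invariant under $\tau_t$ and under $X\mapsto i[\Phi^-(f),X]$ for $f\in\ch_0$. Then $\Phi(f)\in\cZ$ for all $f\in\ch_*$.
\end{proposition}

\begin{proof}
We use real polynomials $Q(x,\lambda)$ of degree at most $2n$ whose coefficients are $O(\x^{-2})$ and, in degrees at least two, exponentially decreasing. For real $G\in C_0^\infty(\rr)$ set
\[
X(Q,G)=\int_\rr\tau_t\big(V[G(t-x)Q]\big)dt.
\]
By Lemma~\ref{ker} the integrand is $O(\langle t\rangle^{-3/2})$ in $\|\cdot\|_B$. This bound depends on $G$ only through $\supp G$ and $\|G\|_\infty$. Let $\cX$ be the space of all $Q$ such that $X(Q,G)\in\cZ$ for every $G$. It contains the polynomials of degree zero.

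\medskip\noindent\emph{Step 1. Let $A\in C^2$, with $A'$ and $A''$ exponentially decreasing. If $A'\lambda\in\cX$, then $(hA)\lambda+gA\,\p_\lambda P\in\cX$.}

Set $w(t,x)=A(x)G(t-x)$ and
\[
f(t)=i(\omega/2)^{1/2}w(t)-(2\omega)^{-1/2}\p_tw(t)\in\ch_*.
\]
Then $2\,\Im(v_x|f(t))=w(t,x)$, and
\[
\frac d{dt}e^{it\omega}f(t)=-e^{it\omega}(2\omega)^{-1/2}\Box w(t),\qquad \Box w=2A'G'(t-x)+(hA)G(t-x).
\]
By Lemma~\ref{ker} iii), $e^{it\omega}f(t)$ has limits $f^\pm$ in $\ch_*$ as $t\to\pm\infty$. As in \eqref{yf} we obtain
\begin{equation}\label{yfw}
\Phi^\pm(f^\pm)=\tau_s(\Phi(f(s)))-\int_s^{\pm\infty}\tau_t\big(\varphi(\Box w(t))+J(w(t))\big)dt.
\end{equation}
Subtracting the two identities gives the claim:
\[
\Phi^-(f^-)-\Phi^+(f^+)=X(2A'\lambda,G')+X((hA)\lambda+gA\,\p_\lambda P,G).
\]

\medskip\noindent\emph{Step 2. If $Q\in\cX$, then $\p_\lambda Q\in\cX$.}

Given $G$, choose $G_0\in C_0^\infty$ equal to $1$ on $\supp G$. Apply \eqref{yfw} to
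\[
w_\nu(t,x)=G_0(t-x)\sin\nu(t-x),\qquad \Box w_\nu=cw_\nu.
\]
Lemma~\ref{ker} ii) and dominated convergence in $t$ give
\[
\sup_s\|\Phi^-(f_\nu^-)-\tau_s(\Phi(f_\nu(s)))\|_B\to0\qquad(\nu\to\infty).
\]
This remains true after replacing $f_\nu^-$ by a vector of $\ch_0$ at distance at most $1/\nu$ in $\ch_*$. For any polynomial $\tilde Q$, the canonical commutation relations give $i[\Phi(f_\nu(s)),V[\tilde Q]]=V[w_\nu(s)\p_\lambda\tilde Q]$. We use this at each time in the integral defining $X$ and find
\[
i\big[\Phi^-(f_\nu^-),X(Q,2G\sin(\nu\,\cdot))\big]=X(\p_\lambda Q,2G\sin^2(\nu\,\cdot))+o(1).
\]
The left side lies in $\cZ$. The right side converges to $X(\p_\lambda Q,G)$, again by Lemma~\ref{ker} ii).

\medskip\noindent\emph{Step 3. Conclusion.}

Apply Step 1, and then Step 2 a total of $2n-2\ge2$ times. This shows that
\[
A'\lambda\in\cX\ \Longrightarrow\ gA\lambda\in\cX.
\]
Let $\gamma(x)=\int_{-\infty}^xg$. Starting from $A=1$, we get $g\gamma^j\lambda\in\cX$ for all $j\ge0$.

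Let $O=\{g>0\}$, and let $q$ be continuous with compact support in $O$. Then $q/g$ is a continuous function of $\gamma$, so $q\lambda\in\cX$ by the Weierstrass theorem. Sums of functions $q(x)G(t-x)$ approximate any $r\in C_0^\infty(\rr\times O)$ uniformly, with supports in a fixed compact set. Hence $\int\tau_t(\varphi(r(t)))dt\in\cZ$ for all such $r$.

For $w\in C_0^\infty(\rr\times O)$, formula \eqref{yfw} holds with $f^\pm=0$. It gives
\[
\int\tau_t(J(w(t)))dt=-\int\tau_t(\varphi(\Box w(t)))dt\in\cZ.
\]
Concentrating $w$ at $t=0$, we get $J(q)\in\cZ$ for $q\in C_0^\infty(O)$. By Lemma~\ref{ker} i) the same holds for every polynomially bounded $q$. Now \eqref{yf} gives $\Phi(f)\in\cZ$ for $f\in\cS_0$, and $\cS_0$ is dense in $\ch_*$.
\end{proof}

\section{The energy of the asymptotic bosons}\label{energy}
In this section we prove Thm.~\ref{thmspec}. Fix $E'\in\sigma(H-H^+)$. We have to show that $E'=E$.

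\subsection{States without radiation}
\begin{lemma}\label{seq}
There are unit vectors $\xi_j\in{\rm Ran}\,\one(|H-E'|\le2/j)$ with the following properties.

i) $a^+(f)\xi_j\to0$ and $a^-(f)\xi_j\to0$ for all $f\in\ch_*$.

ii) $\limsup_j(\xi_j|\dG(\omega\one_{\omega\le\sigma})\xi_j)\le C\sigma$ for $0<\sigma\le1$.

iii) If $\sigma>0$ and $q_i\le\one_{\omega>\sigma}$ are projections tending strongly to $0$, then
\[
\lim_i\limsup_j\,(\xi_j|\dG(q_i)\xi_j)=0.
\]
\end{lemma}

\begin{proof}
For $I$ large enough the projection
\[
\one(|H-H^+-E'|\le1/j)\,\one(H_I^+-H+H^+\le1/j)
\]
is nonzero. It acts on the second factor in \eqref{fact}. Choose a unit vector $\xi_j'$ in its range whose first factor is $\Omega$. On this vector $H=H_I^+$, so $H^+\le1/j$ and $|H-E'|\le2/j$.

Fix $\theta\in C_0^\infty(\rr;[0,1])$ equal to $1$ on $[0,1]$, and set
\[
A_\sigma(y)=\int_0^\infty e^{-iky}k^{1/2}\theta(k/\sigma)a(k)dk.
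\]
Define $A_\sigma^\pm(y)$ in the same way from $a^\pm$. Then $\tau_t(A_\sigma^\pm(y))=A_\sigma^\pm(y+t)$, and Plancherel's formula gives
\[
\int\|A_\sigma^\pm(y)\xi\|^2dy\le2\pi(\xi|H^\pm\xi).
\]
Also $a^-(e^{it\omega}f)\xi_j'\to0$ as $t\to\infty$, by the Riemann--Lebesgue lemma. Set $\xi_j=e^{-it_jH}\xi_j'$. If $t_j\to+\infty$ fast enough, then i) holds, and for every dyadic $\sigma$
\begin{equation}\label{norad}
\int_{-\infty}^0\|A_\sigma^+(y)\xi_j\|^2dy+\int_0^\infty\|A_\sigma^-(y)\xi_j\|^2dy\to0.
\end{equation}

In formula \eqref{yfa} for $A_\sigma^\pm(y)$, the argument of $J$ is a constant multiple of
\[
\int_0^\infty e^{ik(t-y)}k\,\theta(k/\sigma)e(x,-k)dk=O\big(\x^M\sigma^2\langle\sigma(t-y)\rangle^{-2}\big).
\]
The bound follows from two integrations by parts, and it is uniform for bounded $\sigma$. Integrating over $\pm t\ge0$, we get
\[
\|A_\sigma(y)-A_\sigma^\pm(y)\|_B\le C\sigma\langle\sigma y\rangle^{-1}\quad\text{for }\mp y\ge0.
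\]
Together with \eqref{norad} this yields, for $Y\ge0$,
\begin{equation}\label{tail}
\limsup_j\int_{|y|\ge Y}\|A_\sigma(y)\xi_j\|^2dy\le C\sigma\langle\sigma Y\rangle^{-1}.
\end{equation}
The case $Y=0$ gives ii).

For iii), regard $k\mapsto\one_{k>\sigma}a(k)\xi_j$ as a vector of $\ch\otimes\cH$. The quantity to be estimated is the squared norm of its image under $q_i\otimes\one$. Let $\sigma'$ be large and dyadic. The part $k>\sigma'$ has squared norm $O(1/\sigma')$. The part $\sigma<k\le\sigma'$ equals
\[
(2\pi)^{-1}k^{-1/2}\int e^{iky}A_{\sigma'}(y)\xi_j\,dy.
\]
By \eqref{tail}, the contribution of $|y|\ge Y$ is small for large $Y$. The rest is the image of a bounded sequence under $T\otimes\one$, where $T:L^2([-Y,Y];\cc^2)\to\ch$ is compact. Since $\|q_iT\|\to0$, iii) follows.
\end{proof}

\subsection{A stationary limit}
Fix a free ultrafilter and form the Hilbert ultrapower of $\cH$. Its elements are bounded sequences modulo those whose norms tend to $0$ along the ultrafilter. Bounded operators act termwise.

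Let $\hat\cH$ be the closure of the range of $B^{-1}$ in the ultrapower. On $\hat\cH$ we have $B^{-1}=(\hat H-E+1)^{-1}$ for a selfadjoint operator $\hat H\ge E$, and $e^{itH}$ acts as $e^{it\hat H}$. Operators and forms that are bounded by powers of $B$ extend to $\hat\cD=\bigcap_jD(\hat H^j)$ with the same bounds. The class $\Psi$ of $(\xi_j)$ satisfies
\[
\hat H\Psi=E'\Psi,\qquad a^\pm(f)\Psi=0\quad(f\in\ch_*).
\]
Let $\cG$ be the closed span of the vectors $X\Psi$, where $X$ is any product of operators $\Phi^+(f)$ and $\Phi^-(f)$ with $f\in\cS_0$. This subspace reduces $\hat H$.

\begin{lemma}\label{above}
One has $\hat H\ge E'$ on $\cG$.
\end{lemma}
\begin{proof}
Let $f,f'\in\cS_0$ and $t\ge0$. Apply \eqref{yf} with $s=-t/2$ to $\Phi^+(f_t)$ and to $\Phi^-(f')$. By Lemma~\ref{loc} and (S2), both integrals are exponentially small in $t$. Hence, as forms,
\begin{equation}\label{causal}
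[\Phi^+(f_t),\Phi^-(f')]=2i\,\Im(f_t|f')+O(e^{-\kappa't})
\end{equation}
for some $\kappa'>0$. Applying $\tau_t$ gives the same estimate for $[\Phi^+(f),\Phi^-(f'_{-t})]$. Commutators of two fields with the same sign are scalars.

Let $\epsilon>0$ and $\Psi'\in{\rm Ran}\,\one(\hat H\le E'-\epsilon)$. We show that $(\Psi'|X\Psi)=0$ for all such $\epsilon$ and $\Psi'$, by induction on the length of $X$. Assume this for $X$ and for all shorter products, and set
\[
d_1(t)=(\Psi'|\Phi^\pm(f_t)X\Psi),\qquad d_2(t)=(\Psi'|X\Phi^\pm(f_t)\Psi).
\]
Since $d_1(t)=(e^{it\hat H}\Psi'|\Phi^\pm(f)e^{it\hat H}X\Psi)$, the spectrum of $d_1$ lies in $[\epsilon,\infty[$. Since $\Phi^\pm(f_t)\Psi=a^{\pm*}(e^{-it\omega}f)\Psi$, the spectrum of $d_2$ lies in $]-\infty,0]$.

Expand $d_1-d_2$ by the Leibniz rule. The scalar parts of the commutators contribute nothing, by the induction hypothesis. By \eqref{causal}, $d_1-d_2$ therefore decays exponentially as $t\to\pm\infty$. Lemma~\ref{gap} gives $d_1(0)=0$.
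\end{proof}

\begin{lemma}\label{inv}
The space $\cG$ is invariant under $W(f)$ for $f\in\ch_0$.
\end{lemma}
\begin{proof}
The span of the vectors $X\Psi$ is invariant under $e^{it\hat H}$, so it is a core for every power of $\hat H|_\cG$. Hence $\Phi^\pm(f)$ preserves $\cG\cap\hat\cD$ for $f\in\cS_0$, and by density for $f\in\ch_0$. By symmetry it also preserves $\cG^\perp\cap\hat\cD$.

Let $\cZ$ be the space of forms whose extensions vanish between these two subspaces. It satisfies the hypotheses of Prop.~\ref{uc}. Thus $\Phi(f)\in\cZ$.

For $f\in\ch_0$, \eqref{form} gives $W(f)^*BW(f)\le C_fB$. So $s\mapsto W(sf)$ is a unitary group on $\hat\cH$ which preserves the form domain of $\hat H$. By \eqref{opb} its generator agrees with $\Phi(f)$ on $\hat\cD$, and $\Phi(f)B^{-1/2}$ is bounded. The form domain, and hence $\hat\cD$, is therefore a core for the generator. It follows that the projection onto $\cG$ commutes with the group.
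\end{proof}

\subsection{Proof of Thm.~\ref{thmspec}}
Let $\chi\in\cC$ be a unit vector. We replace the bosons of $\xi_j$ with energy above $\sigma$ by $\chi$, and compare energies.

For small $\sigma$, choose finite rank projections $p_i\uparrow\one_{\omega>\sigma}$, with ranges in $\ch_0$, such that $\chi\in\G(p_1\ch)$. Set $q_i=\one_{\omega>\sigma}-p_i$. Let $(e_l)$ be an occupation number basis of $\G(\one_{\omega>\sigma}\ch)$ adapted to the $p_i$, and define
\[
T_l=|\chi)(e_l|\otimes\one\quad\text{on}\quad\cH=\G(\one_{\omega>\sigma}\ch)\otimes\G(\one_{\omega\le\sigma}\ch).
\]
For large $i$ we have $T_l=T_l^{(i)}\G(\one-q_i)$, where $T_l^{(i)}$ is $|\chi)(e_l|$ acting on the factor $\G(p_i\ch)$ only. The operator $T_l^{(i)}$ is an integral of Weyl operators over $p_i\ch$ against a Schwartz function. By Lemma~\ref{inv} and \eqref{equi} it preserves $\cG$.

Now use Lemma~\ref{seq} iii), together with $\one-\G(\one-q_i)\le\dG(q_i)$ and $\dG(p_i)\le H_0/\sigma$. We obtain
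\[
T_l\Psi\in\cG,\qquad\sum_l\|T_l\Psi\|^2=1.
\]
Let $\rho_j=\sum_l|T_l\xi_j)(T_l\xi_j|$. By Lemma~\ref{above} and Fatou's lemma, $E'\le\limsup_j\rho_j(H)$.

The state $\rho_j$ is the product of $\chi$ with the restriction of $\xi_j$ to the soft factor. By Lemma~\ref{seq} ii),
\[
\limsup_j\rho_j(H_0)\le(\chi|H_0\chi)+C\sigma.
\]
Let $V_\sigma$ be obtained from $V$ by restricting all momenta in its kernels to $|k|>\sigma$. Then $\rho_j(V_\sigma)=(\chi|V\chi)$. The kernels of $V-V_\sigma$ tend to $0$ in $\otimes^p\cY$ as $\sigma\to0$, and
\[
\sum_l\|T_l\xi_j\|_{(2n)}^2\le C_\chi\|\xi_j\|_{(2n)}^2\le C_\chi'.
\]
By Lemma~\ref{wick}, $\rho_j(V-V_\sigma)\to0$ uniformly in $j$. Letting $\sigma\to0$ we get $E'\le(\chi|H\chi)$. Since $\cC$ is a core, $E'=E$. This proves $H=E+H^+$.

In \eqref{fact}, $H$ is absolutely continuous on $\Omega^\perp\otimes\mathcal K_I^+$. The orthogonal complement of the union of these spaces is $\ker H^+=\ker(H-E)$. Finally $E\in\sigma(H_I^+)$, so $E+I\subset\sigma(H)$ for every $I$. \qed

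\section{The commutant of the asymptotic fields}\label{commutant}
\subsection{Half-line algebras}
Let $\fL_s$ and $\fR_s$ be the von Neumann algebras generated by the $W(\iota F)$, $F\in C_0^\infty$, with $\supp F\subset\,]-\infty,s[$ and $\supp F\subset\,]s,\infty[$ respectively. They are the half-line algebras of two $U(1)$ currents in the vacuum representation. Haag duality \cite{BS} states that $\fL_s'=\fR_s$. By irreducibility of the Fock representation, $\bigcap_s\fR_s=\cc\one$.

Write $A_t=e^{-itH_0}Ae^{itH_0}$. This map sends $\fL_s$ to $\fL_{s-t}$ and $\fR_s$ to $\fR_{s-t}$.

\begin{lemma}\label{local}
For $L\ge1$, $A\in\fL_{-L}\cup\fR_L$ and $\xi,\xi'\in\cD$,
\[
|(V\xi|A\xi')-(\xi|AV\xi')|\le CL^{-2}\|A\|\,\|B^{2n}\xi\|\,\|B^{2n}\xi'\|.
\]
The same holds on $\cH\otimes l^2$, with the algebras tensored by $B(l^2)$.
\end{lemma}
\begin{proof}
Take $\chi\in C_0^\infty(]-1,1[)$ equal to $1$ near $0$. Multiply the kernels of $V$ by $\prod_i\chi(y_i/L)$, and call the resulting Wick polynomial $V_L$. By Lemma~\ref{ker} i) and \eqref{opb}, $\|V-V_L\|_B\le CL^{-2}$.

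The operator $V_L$ is a $\|\cdot\|_B$-limit of polynomials in fields $\Phi(\iota F)$ with $\supp F\subset\,]-L,L[$. Since $A$ commutes with the corresponding Weyl operators, $(V_L\xi|A\xi')=(\xi|AV_L\xi')$.
\end{proof}

The estimate is uniform over the unit ball of the algebra, whatever the number or the energy of the bosons that $A$ creates. We combine it with the identity
\begin{equation}\label{cook}
\frac d{dt}(\xi(t)|A_t\xi'(t))=i(V\xi(t)|A_t\xi'(t))-i(\xi(t)|A_tV\xi'(t)),\qquad \xi(t)=e^{-itH}\xi.
\end{equation}

Let $\fS_\Lambda$ be the set of normal states with $\rho(H)\le\Lambda$. They are approximated in norm, uniformly, by states supported in $\{H\le\Lambda'\}$ as $\Lambda'\to\infty$. In the next two lemmas it therefore suffices to treat states of the latter kind.

\subsection{Stability and compactness}
\begin{lemma}\label{stab}
There is a function $\epsilon_\Lambda(L)$, tending to $0$ as $L\to\infty$, such that for all $\rho_1,\rho_2\in\fS_\Lambda$
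\[
\max\Big(\|\rho_1-\rho_2\|^2_{(\fM^+)'},\ \sup_{t\ge0}\|(\rho_1-\rho_2)\circ\tau_t\|^2_{\fR_{-L}}\Big)\le4\|\rho_1-\rho_2\|_{\fR_{-L}}+\epsilon_\Lambda(L).
\]
\end{lemma}
\begin{proof}
Represent $\rho_1,\rho_2$ by unit vectors $\xi_1,\xi_2\in\cH\otimes l^2$ of bounded energy, and let $d=\|\rho_1-\rho_2\|_{\fR_{-L}}$. By \eqref{uhl} and Kaplansky's density theorem there is a finite sum
\[
A=\sum_iW(\iota F_i)\otimes b_i,\qquad \supp F_i\subset\,]-\infty,-L[,\qquad\|A\|\le1,
\]
such that $|(\xi_1|A\xi_2)|\ge1-d/2-1/L$. By \eqref{cook} and Lemma~\ref{local},
\[
|(\xi_1(t)|A_t\xi_2(t))|\ge1-d/2-C/L\qquad(t\ge0).
\]
The contraction $A_t$ commutes with $\fR_{-L}\otimes\one$. Moreover $\tau_t(A_t)$ converges strongly to a contraction in $\fM^+\otimes B(l^2)$. Both bounds now follow from the second inequality in \eqref{uhl}, since $4(1-\mathsf F^2)\le8(1-\mathsf F)$.
\end{proof}

\begin{lemma}\label{comp}
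Given $L$, $\Lambda$ and $\epsilon>0$, there is $\alpha>0$ such that
\[
\limsup_{t\to+\infty}\rho(\tau_t(X^*X))\le\epsilon
\]
for all $\rho\in\fS_\Lambda$ and all contractions $X\in\fR_{-L}$ with $\|X\Omega\|\le\alpha$.
\end{lemma}
\begin{proof}
We may assume that $\rho$ is given by a unit vector $\xi$ of bounded energy. Let $\rho_\Omega$ be the state given by $\Omega$. For $A\in\fR_{L'}$, apply \eqref{cook} to $A_{-t}$ on the time interval $[0,t]$. Lemma~\ref{local} gives
\[
\|\rho\circ\tau_t-\rho_\Omega\|_{\fR_{L'}}\le C/L'+\|\rho-\rho_\Omega\|_{\fR_{L'+t}}.
\]
The last term tends to $0$ as $t\to\infty$, because $\bigcap_s\fR_s=\cc\one$ and the unit ball of $B(\cH)$ is weakly compact. By \eqref{uhl}, for each large $t$ there is a contraction $A\in\fL_{L'}$ with
\[
\|\xi(t)-A\Omega\|\le CL'^{-1/2}.
\]

The vector valued function $G(s)=Xe^{-isH_0}A\Omega$ is holomorphic for $\Im\,s<0$, continuous up to the boundary, and bounded by $1$. For real $s\ge L+L'$, the operator $A_s$ lies in $\fL_{-L}$ and commutes with $X$, so $\|G(s)\|\le\alpha$. By the two constants theorem,
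\[
\|G(-ir)\|\le\alpha^\vartheta\qquad(r>0),
\]
where $\vartheta>0$ is the harmonic measure of $[L+L',\infty[$ seen from $-ir$. By \eqref{form} we also have $\|(\one-e^{-rH_0})\xi(t)\|\le Cr^{1/2}$. Altogether
\[
\|X\xi(t)\|\le Cr^{1/2}+CL'^{-1/2}+\alpha^\vartheta.
\]
Choose first $r$ and $L'$, and then $\alpha$.
\end{proof}

Let $\mathcal K_{L,\Lambda}$ be the weak-$*$ closure of the set of all limit points of $\rho\circ\tau_t|_{\fR_{-L}}$ as $t\to+\infty$, for $\rho\in\fS_\Lambda$. By Lemma~\ref{comp}, its elements tend to $0$ along any net of projections decreasing to $0$. So they are normal, and $\mathcal K_{L,\Lambda}$ is a weakly compact subset of the predual of $\fR_{-L}$.

\subsection{Proof of Thm.~\ref{thmac}}
\emph{Limit points.} Let $f,f'\in\ch_*$. As $t\to+\infty$ we have $\|W^+(f_t')-W(f_t')\|_B\to0$ and $\Im(f|f_t')\to0$. Hence every weak limit point of $\tau_t(W(f))$ lies in $(\fM^+)'$. By Thm.~\ref{thmspec}, $e^{itH}\in\fM^+$, so $\tau$ acts trivially on $(\fM^+)'$. In particular, for each $t$,
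\begin{equation}\label{slow}
\tau_{s+t}(W(f))-\tau_s(W(f))\to0\quad\text{weakly as }s\to+\infty.
\end{equation}

\emph{Existence of the limits.} Let $\rho\in\fS_\Lambda$, and let $\rho_\infty$ be a weak-$*$ limit point of $\rho\circ\tau_t$. Let $W=W(\iota F)$ with $F\in C_0^\infty$, and take $L$ so large that $W\in\fR_{-L}$. The state $\rho_\infty$ is normal on $\fR_{-L}$. By Mazur's theorem there are convex combinations $\bar\rho_j$ of the states $\rho\circ\tau_t$, $t\ge j$, such that
\begin{equation}\label{mazur}
\|\bar\rho_j-\rho_\infty\|_{\fR_{-L}}\to0.
\end{equation}
Apply Lemma~\ref{stab} to $\bar\rho_j$ and $\bar\rho_{j'}$, and let $j'\to\infty$ using \eqref{slow}. We obtain
\[
\limsup_j\,\sup_{t\ge0}|\bar\rho_j(\tau_t(W))-\rho_\infty(W)|^2\le\epsilon_\Lambda(L).
\]
Every limit point $Z$ of $\tau_t(W)$ satisfies $\bar\rho_j(Z)=\rho(Z)$. Letting $L\to\infty$ gives $\rho(Z)=\rho_\infty(W)$. So the limit point is unique. By \eqref{equi}, $W_\infty^+(f)$ exists for all $f\in\ch_*$.

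\emph{The limits are vacua.} Let $\rho$ have finite energy. Let $\rho_I$ be obtained from $\rho$ by replacing the first factor in \eqref{fact} by $\Omega$. Then $\rho_I=\rho$ on $(\fM^+)'$, and $\rho_I(H)=\rho(H_I^+)\to E$ by Thm.~\ref{thmspec}. For each $I$,
\[
\rho_I(\tau_t(W(f)))\to\rho(W_\infty^+(f))\qquad(t\to+\infty).
\]
A diagonal argument, using \eqref{equi}, shows that the limit is a vacuum. The same argument extends this to all normal $\rho$ by norm approximation. This proves i). It also shows that the restrictions of the states in $\fS_{E+1}$ are norm dense among the normal states of $(\fM^+)'$.

\emph{The commutant.} Fix $L$ with $\epsilon_{E+1}(L)\le2$. For normal $\rho$, the limit points of $\rho\circ\tau_t$ on $\fR_{-L}$ are normal, so they are determined by the numbers $\rho(W_\infty^+(f))$. Hence there is a linear contraction
\[
T:\big((\fM^+)'\big)_*\to(\fR_{-L})_*,\qquad T\big(\rho|_{(\fM^+)'}\big)=\lim_{t\to+\infty}\rho\circ\tau_t|_{\fR_{-L}},
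\]
where the limit is weak. Given $\rho_1,\rho_2\in\fS_{E+1}$, apply Mazur's theorem to $\rho_1-\rho_2$ as in \eqref{mazur}, and then Lemma~\ref{stab}. By density we obtain
\[
\|\mu_1-\mu_2\|^2\le4\|T(\mu_1-\mu_2)\|+2
\]
for all normal states $\mu_1,\mu_2$ of $(\fM^+)'$.

Let $\mathcal E$ be the space of hermitian normal functionals $\mu$ on $(\fM^+)'$ with $\mu(\one)=0$. Each is a multiple of a difference of two states at distance $2$. Therefore
\[
\|T\mu\|\ge\|\mu\|/4\qquad(\mu\in\mathcal E).
\]
Also $T$ maps the unit ball of $\mathcal E$ into a weakly compact set, because it maps states into $\mathcal K_{L,E+1}$. So $\mathcal E$ is reflexive, and hence so is $(\fM^+)'$. An infinite dimensional von Neumann algebra contains $l^\infty$, so $(\fM^+)'$ is finite dimensional.

Finally, a hermitian functional $\mu$ that vanishes on all $W_\infty^+(f)$ lies in $\mathcal E$ and satisfies $T\mu=0$. So $\mu=0$. The span of the $W_\infty^+(f)$ is stable under adjoints, and therefore equals $(\fM^+)'$. \qed

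\section{Wave operators}\label{wave}
\subsection{Proof of Thm.~\ref{thmwave} i)}
Let $\Pi_s=\one(H\le E+s)$, and let $u$ be a component of $e(\cdot,0)$. We claim that
\begin{equation}\label{sus}
\|\Pi_sJ(u)\Pi_s\|\le Cs^{1/2}\qquad(0<s\le1).
\end{equation}
If $\ell\ge1$, then $u=0$. If $\ell=0$, then \eqref{form} gives $H_{ru}\le H+rJ(u)+Cr^2B$ for $|r|\le1$. For a unit vector $\xi\in{\rm Ran}\,\Pi_s$ and small $r$, condition \eqref{reg} with $m=0$ now gives
\[
r(\xi|J(u)\xi)\ge-s-Cr^2.
\]
Taking for $r$ a small multiple of $\pm s^{1/2}$ proves \eqref{sus}.

Let $\xi\in{\rm Ran}\,\Pi_\epsilon$ be a unit vector, with $\epsilon\le\sigma\le1$. Formula \eqref{pull} for $p=1$ reads
\[
a(k)\xi=(H-E+k)^{-1}\big(a(k)(H-E)\xi-J(v_\cdot(k))\xi\big).
\]
By \eqref{sus} and \eqref{opb}, $\|\Pi_sJ(u)\xi\|^2\le Cs$ for $s\ge\epsilon$. Hence
\[
\|(H-E+k)^{-1}J(u)\xi\|\le Ck^{-1/2}\qquad(k\ge\epsilon).
\]
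For $k\le1$ we have $v_x(k)=-i(k/4\pi)^{1/2}(e(x,0)+O(k\x^M))$. So the term containing $J$ is $O(1)$ for $\epsilon\le k\le1$. It is $O(k^{-3/2})$ for $k\ge1$. We conclude that
\begin{equation}\label{number}
(\xi|\dG(\one_{\omega>\sigma})\xi)\le C+C\epsilon^2\sigma^{-3}.
\end{equation}

Let $\varpi=\lim\rho_j$ be a vacuum. After a change that is small in norm, we may assume that $\rho_j$ is supported in ${\rm Ran}\,\Pi_{\epsilon_j}$ with $\epsilon_j\to0$. By Thm.~\ref{hoe} all moments of the fields are bounded in $j$, so they converge to those of $\varpi$. By \eqref{number}, the number form of $\varpi$ over $\ch_0$ is finite. So $\varpi$ is given by a density matrix on $\cH$, first over $\ch_0$ and then, by continuity, over $\ch_*$.

The forms $H_0$ and $\|\cdot\|_{(2n)}^2$ are increasing limits of polynomials in the fields. Hence both are finite in the state $\varpi$, and $\varpi(H_0)\le\liminf\rho_j(H_0)$. By Lemma~\ref{wick}, $V$ is approximated by such polynomials uniformly in $j$, so $\rho_j(V)\to\varpi(V)$. It follows that $\varpi(H)\le E$.

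Vacua exist by Thm.~\ref{thmac}. Thus $H$ has a ground state $\xi_0$, and by Thm.~\ref{basic} it is the only vacuum. By Thm.~\ref{thmac} the representations $W^\pm$ are irreducible. They satisfy $a^\pm(f)\xi_0=0$, since $H^\pm\xi_0=0$. Therefore $\Omega^\pm W(f)\Omega=W^\pm(f)\xi_0$ defines unitary operators with the required properties. \qed

\subsection{Proof of Thm.~\ref{thmwave} ii)}
We remove $m$ by a shift of the field that is not unitarily implementable, as is done for the Nelson model in \cite{Ar2}. We have
\[
z(k)=-i(4\pi k)^{-1/2}b(k),\qquad b(k)=\int g(x)u_0(x)e(x,-k)dx.
\]
So $\omega z\in\ch_*$. Since $m\ne0$, Lemma~\ref{eig} iii) gives $b(0)\ne0$, and hence $z\notin\ch$. Set
\[
\zeta_t(x)=2\,\Re(v_x|z_t)=\frac1{4\pi}\int_\rr e^{-itk}e(x,k)\cdot b(k)\,dk,\qquad\zeta=\zeta_0.
\]
By Lemma~\ref{eig} ii), $\zeta_t(x)=O(\x^M\langle t\rangle^{-2})$. Write $V(\varphi+w)$ for $V[gP(\cdot,\lambda+w)]$, and let
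\[
H_0^z=H_0+\Phi(\omega z)+(z|\omega z),\qquad\tilde H=H_0^z+V(\varphi+\zeta).
\]
Since $\Phi(\omega z)=\varphi(gu_0)$, the operator $\tilde H$ is, up to a constant, the Hamiltonian with polynomial $P(x,\lambda+\zeta)+u_0\lambda$. It satisfies (S2).

For $f\in\ch$, conjugation by $W(-if)$ shifts $a(k)$ by $f(k)$. Conjugate $H_u$ in this way with $f=\one_{\omega>\sigma}z$. By \eqref{form}, the result differs from $H_0^z+V(\varphi+\zeta+u)$ by a form whose relative norm tends to $0$ with $\sigma$. Hence
\[
\inf\sigma(\tilde H_u)=E(u)+\int gu_0u\,dx=E(u)-m(u).
\]
So part i) applies to $\tilde H$. Let $\tilde W^\pm$ and $\tilde\Omega^\pm$ be its asymptotic Weyl operators and wave operators.

The unitary $U(t)=e^{-itH_0}e^{itH_0^z}$ equals $W(-i(z-z_t))$ up to a phase \cite{De}. It shifts $\varphi$ by $\zeta-\zeta_t$. The derivative of $Y(t)=e^{itH}U(t)e^{-it\tilde H}$ is therefore
\begin{align*}
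Y'(t)&=ie^{itH}U(t)\big(V(\varphi+\zeta-\zeta_t)-V(\varphi+\zeta)\big)e^{-it\tilde H}\\
&=ie^{itH}\big(V(\varphi)-V(\varphi+\zeta_t)\big)U(t)e^{-it\tilde H}.
\end{align*}
By \eqref{opb} for $\tilde H$ and for $H$, both $Y(t)$ and $Y(t)^*$ converge strongly as $t\to\pm\infty$. The limits $Y^\pm$ are thus unitary.

For $f\in\ch_*$ the Riemann--Lebesgue lemma gives $(f_t|z-z_t)\to-(f|z)$. Hence
\[
Y^{\pm*}W^\pm(f)Y^\pm=e^{-2i\Re(f|z)}\tilde W^\pm(f).
\]
Set $\Omega^\pm=Y^\pm\tilde\Omega^\pm$. This operator turns $a^\pm(k)$ into $a(k)-z(k)$. By Thm.~\ref{thmspec} it turns $H-E$ into $H_0^{-z}$. A ground state would satisfy $a(k)\xi=z(k)\xi$, which is impossible because $z\notin\ch$. \qed

\subsection{Proof of Thm.~\ref{thmwave} iii)}
By Thm.~\ref{basic}, the function $E(u)$ is locally bounded, and \eqref{form} holds for $H_u$ locally uniformly in $u$. The operator $H_{u+u'}+H_{u-u'}-2H_u$ has the form $V[gQ]$, where $Q$ has degree less than $2n$ and coefficients $O(|u'|^2\x^M)$. Evaluating it on a minimizing sequence for $H_u$ gives
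\[
E(u+u')+E(u-u')\le2E(u)+C|u'|^2
\]
for $u,u'$ in bounded sets. Thus $E(u)-C|u|^2$ is concave on each ball, for a suitable $C$. By Alexandrov's theorem, $E$ has a second order Taylor expansion at almost every $u$. At such a point $H_u$ satisfies \eqref{reg}. \qed

\appendix
\section{Generalized eigenfunctions}\label{app}
\subsection{Proof of Lemma~\ref{eig}}
Let $-y''+cy=k^2y$ with $k$ real and $c=O(\x^{-2})$. The quantity
\[
\mathcal I=|y'|^2+(k^2+\x^{-2})|y|^2
\]
satisfies $|\mathcal I'|\le C\x^{-1}\mathcal I$. So for $|k|\le2$ the transfer matrix is polynomially bounded in its two space variables. By Duhamel's formula, so are its $k$-derivatives.

For $x\ge R$, with $R$ large, write $c=\ell(\ell+1)(x-x_+)^{-2}+r$ with $r$ rapidly decreasing. When $r=0$, the Jost solution is the Riccati--Hankel function
\[
f^0(x,k)=e^{ikx}p_\ell\big(1/(ik(x-x_+))\big),
\]
where $p_\ell$ is a real polynomial of degree $\ell$ with $p_\ell(0)=1$. The Jost solution $f_+\sim e^{ikx}$ of $h$ solves the Volterra equation
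\[
f_+(x,k)=f^0(x,k)+\int_x^\infty G(x,x',k)r(x')f_+(x',k)dx',
\]
where $G$ is the Cauchy kernel of the equation with $r=0$. For $|k|\le2$, the kernel $G$ and its $k$-derivatives are polynomially bounded, by the first paragraph. For $|k|\ge1$ they gain a factor $|k|^{-1}$, by the expression of $G$ in terms of $f^0(\cdot,\pm k)$.

Iteration then gives two facts.
\begin{itemize}
\item The function $\tilde f_+=(ik)^\ell f_+$ is smooth in $k$, with polynomially bounded derivatives for $|k|\le2$. At $k=0$ it is asymptotic to a nonzero multiple of $x^{-\ell}$ at $+\infty$.
\item For $|k|\ge1$, the functions $f_+-e^{ikx}$ and $k^{-1}f_+'-ie^{ikx}$ are $O(\x^M|k|^{-1})$, and so is each of their $k$-derivatives.
\end{itemize}
These bounds extend to $x\le R$. For $|k|\le2$ use the transfer matrix. For $|k|\ge1$ use the Volterra equation with kernel $k^{-1}\sin k(x-x')$ and the fact that $c\in L^1$. The solution $f_-\sim e^{-ikx}$ at $-\infty$ is treated in the same way.

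Let $\mathcal W=f_+'f_--f_+f_-'$. It does not vanish for real $k\ne0$, and $\mathcal W/(2ik)-1$ is $O(|k|^{-1})$ at infinity with all its derivatives. The function $\tilde{\mathcal W}=(ik)^{2\ell}\mathcal W$ is smooth.

Suppose that $\tilde{\mathcal W}(0)=0$. Then $hu=0$ has a bounded solution $u\ne0$. For cutoffs $\chi_R=\chi(\cdot/R)$ we get $(\chi_Ru|h\chi_Ru)=\|\chi_R'u\|^2\to0$, which contradicts \eqref{hardy}. So $\tilde{\mathcal W}(0)\ne0$.

Set $\psi_\pm=2ikf_\pm/\mathcal W$. Statement i) is the standard eigenfunction expansion for an integrable potential on the line; $h$ has no eigenvalue in $]-\infty,0]$ by \eqref{hardy}. Statements ii) and iii) follow from the bounds above and the formula
\[
e_\pm=2(ik)^\ell\tilde f_\pm/\tilde{\mathcal W}.\qquad\qed
\]

\subsection{Proof of Lemma~\ref{loc}}
By \eqref{vx} and \eqref{wf},
\[
w_{\iota F}(t,x)=-\frac1{4\pi}\int_\rr e^{-itk}\psi(x,k)\cdot\hat F(k)\,dk.
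\]
Let $\mathsf C(k)$ be the matrix with rows $\psi(0,k)$ and $\p_x\psi(0,k)$. Its determinant is $-4(ik)^{2\ell+2}/\tilde{\mathcal W}$. So $(ik)^{2\ell+2}\mathsf C(k)^{-1}$ is continuous, polynomially bounded, and invertible for $k\ne0$. Define
\[
\cS_0=\{\iota F:\ \hat F=(ik)^{2\ell+2}\mathsf C^{-1}\hat G,\ \ G\in C_0^\infty(\rr;\rr^2)\}.
\]
This space is invariant under $e^{it\omega}$, and its elements decrease rapidly in $k$. A vector orthogonal to $\cS_0$ would give a tempered function that annihilates every $\hat G$, so $\cS_0$ is dense.

For $f\in\cS_0$, the Cauchy data of $w_f$ on the line $x=0$ are a multiple of $G^{(2\ell+2)}$. They are supported in some interval $|t|\le R$. Finite propagation speed for the equation $\p_x^2w=\p_t^2w+cw$, regarded as an evolution in $x$, gives $w_f=0$ for $|t|\ge|x|+R$. \qed

\begin{thebibliography}{GKL}
\bibitem[Al]{Al} P.~M. Alberti, A note on the transition probability over $C^*$-algebras, Lett. Math. Phys. 7 (1983).
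\bibitem[Ar1]{Ar1} A. Arai, Rigorous theory of spectra and radiation for a model in quantum electrodynamics, J. Math. Phys. 24 (1983).
\bibitem[Ar2]{Ar2} A. Arai, Ground state of the massless Nelson model without infrared cutoff in a non-Fock representation, Rev. Math. Phys. 13 (2001).
\bibitem[Bo]{Bo} H.-J. Borchers, \"Uber die Vollst\"andigkeit lorentzinvarianter Felder in einer zeitartigen R\"ohre, Nuovo Cimento 19 (1961).
\bibitem[BR]{BR} O. Bratteli, D.~W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.
\bibitem[BS]{BS} D. Buchholz, H. Schulz-Mirbach, Haag duality in conformal quantum field theory, Rev. Math. Phys. 2 (1990).
\bibitem[Bu]{Bu} D. Buchholz, Collision theory for massless bosons, Comm. Math. Phys. 52 (1977).
\bibitem[Bur]{Bur} D. Bures, An extension of Kakutani's theorem on infinite product measures to the tensor product of semifinite $w^*$-algebras, Trans. Amer. Math. Soc. 135 (1969).
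\bibitem[De]{De} J. Derezi\'nski, Van Hove Hamiltonians: exactly solvable models of the infrared and ultraviolet problem, Ann. Henri Poincar\'e 4 (2003).
\bibitem[DG]{DG} J. Derezi\'nski, C. G\'erard, Spectral and scattering theory of spatially cut-off $P(\varphi)_2$ Hamiltonians, Comm. Math. Phys. 213 (2000).
\bibitem[DG2]{DG2} J. Derezi\'nski, C. G\'erard, Scattering theory of infrared divergent Pauli--Fierz Hamiltonians, Ann. Henri Poincar\'e 5 (2004).
\bibitem[DGK]{DGK} W. De Roeck, M. Griesemer, A. Kupiainen, Asymptotic completeness for the massless spin-boson model, Adv. Math. 268 (2015), arXiv:1301.2357.
\bibitem[DK]{DK} W. De Roeck, A. Kupiainen, Approach to ground state and time-independent photon bound for massless spin-boson models, Ann. Henri Poincar\'e 14 (2013).
\bibitem[DT]{DT} W. Dybalski, Y. Tanimoto, Asymptotic completeness in a class of massless relativistic quantum field theories, Comm. Math. Phys. 305 (2011).
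\bibitem[FS]{FS} J. Faupin, I.~M. Sigal, On Rayleigh scattering in non-relativistic quantum electrodynamics, Comm. Math. Phys. 328 (2014).
\bibitem[Ge]{Ge} C. G\'erard, On the scattering theory of massless Nelson models, Rev. Math. Phys. 14 (2002).
\bibitem[GKL]{GKL} R. Gohm, B. K\"ummerer, T. Lang, Non-commutative symbolic coding, Ergodic Theory Dynam. Systems 26 (2006).
\bibitem[GP]{GP} C. G\'erard, A. Panati, Spectral and scattering theory for space-cutoff $P(\varphi)_2$ models with variable metric, arXiv:0806.4377.
\bibitem[GP2]{GP2} C. G\'erard, A. Panati, Spectral and scattering theory for some abstract QFT Hamiltonians, arXiv:0806.4597.
\bibitem[GRS]{GRS} F. Guerra, L. Rosen, B. Simon, The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics, Ann. of Math. 101 (1975).
\bibitem[KLU]{KLU} Y. Kurylev, M. Lassas, G. Uhlmann, Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations, Invent. Math. 212 (2018).
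\bibitem[KM]{KM} B. K\"ummerer, H. Maassen, A scattering theory for Markov chains, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 3 (2000).
\bibitem[Ro]{Ro} L. Rosen, The $(\phi^{2n})_2$ quantum field theory: higher order estimates, Comm. Pure Appl. Math. 24 (1971).
\bibitem[RS]{RS} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics IV}, Academic Press, 1978.
\bibitem[Sp1]{Sp1} H. Spohn, Ground state(s) of the spin-boson Hamiltonian, Comm. Math. Phys. 123 (1989).
\bibitem[Sp2]{Sp2} H. Spohn, Asymptotic completeness for Rayleigh scattering, J. Math. Phys. 38 (1997).
\bibitem[Uh]{Uh} A. Uhlmann, The ``transition probability'' in the state space of a $*$-algebra, Rep. Math. Phys. 9 (1976).
\bibitem[Wa]{Wa} K. Wada, Spectral analysis of a massless charged scalar field with spacial cut-off, arXiv:1405.3773.
\end{thebibliography}
\end{document}
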